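\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=violet]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\Dbar}{\overline D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\hol}[1]{[\![#1]\!]}
\DeclareMathOperator{\osc}{osc}
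\allowdisplaybreaks
\title{Global pathwise mild solutions for stochastic triangular cross-diffusion systems in every space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study triangular cross-diffusion systems without self-diffusion, driven by multiplicative It\^o noise, on smooth bounded domains of any dimension. We prove that they have a unique global nonnegative solution, continuous in space and time, for cross-diffusion of any size and competition terms of any polynomial degree. The proof combines the pathwise mild formulation, which admits anticipating test functions, with the fact that the random motility is almost constant on all but a bounded number of dyadic scales around each point. The result covers the stochastic triangular Shigesada--Kawasaki--Teramoto model. Without noise, it gives global bounded classical solutions of this model in all dimensions.
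\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the global well-posedness of stochastic cross-diffusion systems of the form
\begin{equation}\label{eq:main}
\begin{cases}
\dd u_i=[\Delta(\mu_i(v)u_i)+f_i(u,v)]\,\dd t+\sigma_i(x,u,v)\,\dd W_t, & i=1,\dots,m,\\
\dd v_j=[d_j\Delta v_j+g_j(u,v)]\,\dd t+\eta_j(x,u,v)\,\dd W_t, & j=1,\dots,n,\\
\partial_\nu(\mu_i(v)u_i)=\partial_\nu v_j=0 & \text{on }\partial D,\\
(u,v)(0)=(u_0,v_0),
\end{cases}
\end{equation}
where $D\subset\R^N$ is a smooth bounded domain and $W$ is a sequence of independent Brownian motions. The densities $u_i\ge0$ move with motilities $\mu_i(v)>0$. They act back on the densities $v_j\geq 0$ through competition or consumption. The main example is the triangular model of Shigesada, Kawasaki and Teramoto (SKT) \cite{SKT}, in which $m=n=1$ and
\begin{equation}\label{eq:SKT}
\mu(v)=d_0+a_0v,\qquad f=u(r_1-c_{11}u-c_{12}v),\qquad g=v(r_2-c_{21}u-c_{22}v),
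\end{equation}
with $d_0>0$ and all other constants nonnegative. A second example is chemotaxis with local sensing and consumption of the signal,
\begin{equation}\label{eq:cons}
\mu>0\ \text{ smooth on }[0,\infty),\qquad f=0,\qquad g=-uv.
\end{equation}
We show that \eqref{eq:main} has a unique global solution for every $N\ge1$, provided that the reactions are bounded above by linear functions, the noise coefficients grow at most linearly, and $g$ is polynomially bounded. The precise statement is Theorem~\ref{thm:global}.

Global regularity for \eqref{eq:SKT} is an old question even without noise. Lou, Ni and Wu \cite{LNW} settled the case $N=2$. In higher dimensions, results were for a long time restricted to weak cross-diffusion \cite{CLY} or to models with an additional self-diffusion term $\Delta(u^2)$, for which Hoang, Nguyen and Phan \cite{HNP} treated all $N$. The strongest result for \eqref{eq:SKT} itself that we know of is due to Bouton, Desvillettes and Dietert \cite{BDD}, who obtained global strong solutions for $N\le4$. Bertolino \cite{Ber} proved blow-up criteria for more general triangular systems, and global existence for two species if $N\le2$. Weak solutions for competition terms of power type were constructed in \cite{DT}. For \eqref{eq:cons}, Li and Winkler \cite{LW} found global classical solutions if $N\le2$ and weak solutions if $N\ge3$.

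Less is known in the presence of noise. Kuehn and Neam\c tu \cite{KN} constructed local pathwise mild solutions of quasilinear equations, including an SKT model, and a general local theory is given in \cite{AV}. Global martingale solutions of SKT systems with an entropy structure were obtained in \cite{DJZ,BHJ}. We are not aware of a global existence and uniqueness theorem for \eqref{eq:main} with the coefficients \eqref{eq:SKT}.

The equation for $u_i$ has the random, time-dependent generator $A(t,\omega)=\Delta(\mu_i(v(t,\omega))\,\cdot\,)$. Its evolution family $U(t,s,\omega)$ is not adapted as a function of $s$, so $\int_0^tU(t,s,\omega)\,\dd Y_s$ is not an It\^o integral. Pronk and Veraar \cite{PV} replaced this integral by
\begin{equation}\label{eq:PV}
U(t,0,\omega)Y_t-\int_0^tU(t,s,\omega)A(s,\omega)(Y_t-Y_s)\,\dd s ,
\end{equation}
which only requires the martingale $Y$ to be H\"older continuous. Blessing, Seitz, Sonner and Tang \cite{BSST} turned this formula into a method for global existence. They subtract an Ornstein--Uhlenbeck-type process, derive a weak a-priori bound, and improve it path by path through parabolic smoothing. Their generators are prescribed and satisfy the Kato--Tanabe conditions uniformly. We adopt their strategy, but our generator is part of the unknown, and a-priori it has no modulus of continuity.

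Two observations overcome this difficulty. First, $v_j$ is the difference of an Ornstein--Uhlenbeck-type process, whose H\"older norm is controlled independently of $u$, and a bounded supersolution of the heat equation. Around any point, such a supersolution is almost constant on all but a bounded number of dyadic scales. Second, a bounded number of exceptional scales is harmless in a bootstrap from $L^1$ to $L^\infty$. The H\"older norm of $\mu_i(v)$ then enters the estimate only through an arbitrarily small power, and this removes all restrictions on the dimension and on the degree of $g$. The exceptional scales and the test functions in the bootstrap depend on the future of the noise. The integration by parts behind \eqref{eq:PV} is what allows us to use them.

Several other tools are borrowed. We use the duality method of Pierre and Schmitt \cite{PS}, Levi's freezing of coefficients, and an iteration of Campanato type. For such iterations applied to equations in double divergence form, with coefficients of Dini mean oscillation, see \cite{DEK}. Counting exceptional scales by means of a bounded monotone quantity is familiar from quantitative stratification \cite{CN}. Systems with self-diffusion and non-triangular systems are not treated here.

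The article is organized as follows. Section~\ref{sec:pre} collects heat kernel estimates and the pathwise representation formulas. In Section~\ref{sec:loc} we construct local solutions and decompose $v$. Section~\ref{sec:glob} contains the counting argument, the bootstrap and the global existence theorem. It closes with bounds that are uniform in time for the deterministic systems.

\section{Preliminaries}\label{sec:pre}

\subsection{The heat semigroup and the noise}

Let $D\subset\R^N$, $N\ge1$, be bounded, connected and smooth. We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(D)$ and its extension to dual pairs, and
\[
H^2_\nu:=\{\varphi\in H^2(D):\partial_\nu\varphi=0\text{ on }\partial D\}.
\]
Vectors carry the maximum norm, and $y^\pm:=\max\{\pm y,0\}$. Constants denoted by $C$ may change from line to line.

Let $P_t$ be the Neumann heat semigroup. Its kernel $\Gamma_t(x,y)$ is smooth and symmetric and has unit mass. For $0<t\le T$ it satisfies
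\begin{align}
\Gamma_t(x,y)+t^{1/2}|\nabla_x\Gamma_t(x,y)|+t|\Delta_x\Gamma_t(x,y)|&\le Ct^{-N/2}e^{-c|x-y|^2/t},\label{eq:upper}\\
\Gamma_t(x,y)&\ge C^{-1}t^{-N/2}e^{-|x-y|^2/(ct)},\label{eq:lower}
\end{align}
where $c,C>0$ depend on $D$ and $T$; see \cite{EI} and \cite{CK}, respectively. Throughout we fix
\[
\alpha\in(0,\tfrac12),\qquad p:=4N .
\]
The upper bound gives the usual smoothing estimates
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|P_t\|_{L^p\to L^\infty}+t\|\Delta P_t\|_{L^p\to L^\infty}\le Ct^{-1/8},\qquad \|P_t\|_{L^\infty\to C^\alpha}\le Ct^{-\alpha/2},\\
\|P_t\varphi\|_{C^\alpha}+t^{-\alpha/2}\|P_t\varphi-\varphi\|_\infty\le C\|\varphi\|_{C^\alpha}.
\end{gathered}
\end{equation}
We also need maximal regularity \cite{Lam}. Let $1<q<\infty$, $0<\lambda\le a\le\Lambda$ and $I=[s,t_0]$ with $|I|\le1$. Then $\phi(t)=\int_t^{t_0}P_{a(t'-t)}F(t')\,\dd t'$ satisfies
\begin{equation}\label{eq:MR}
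\|\partial_t\phi\|_{L^q(I\times D)}+\|\Delta\phi\|_{L^q(I\times D)}\le C(D,q,\lambda,\Lambda)\|F\|_{L^q(I\times D)}.
\end{equation}

For an interval $I$, let $\cC^\alpha(I)$ be the space of functions on $I\times\Dbar$ that are $\alpha$-H\"older continuous for the parabolic distance $|t-s|^{1/2}+|x-y|$. For $Y:I\to L^p(D)$ we set
\[
\hol{Y}_I:=\sup_{s,t\in I,\ s\ne t}\frac{\|Y_t-Y_s\|_{L^p}}{|t-s|^{3/8}} .
\]
Let $W=(W^l)_{l\in\N}$ be independent Brownian motions on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t)_{t\geq 0},\PP)$ satisfying the usual conditions. For an $\ell^2$-valued integrand we write $G\,\dd W=\sum_lG_l\,\dd W^l$.

\begin{lemma}\label{lem:noise}
Let $Y_t=\int_0^tF\,\dd s+\int_0^tG\,\dd W$, where $F$ and $G$ are progressively measurable and $|F(t,x)|+\|G(t,x)\|_{\ell^2}\le L(t)$ for a process $L$. Then, for $k\ge\max\{p,17\}$,
\[
\E\hol{Y}_{[0,T]}^k\le C(D,T,k)\,\E\int_0^TL(t)^k\,\dd t .
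\]
\end{lemma}
\begin{proof}
The Burkholder--Davis--Gundy inequality at fixed $x$ and H\"older's inequality give
\[
\E\|Y_t-Y_s\|_{L^p}^k\le C|t-s|^{k/2-1}\,\E\int_0^TL(t')^k\,\dd t'.
\]
Since $\frac12-\frac2k>\frac38$, Kolmogorov's continuity theorem yields the claim.
\end{proof}

\subsection{Pathwise mild solutions}

The statements of this subsection are deterministic and will be applied for fixed $\omega$. Let $I=[s,T]$, let $\mu:I\times D\to[\lambda,\Lambda]$ be measurable with $\lambda>0$, and let $\hol Y_I<\infty$. We say that $w\in L^2(I\times D)\cap C(I;H^1(D)')$ solves
\begin{equation}\label{eq:lin}
\dd w=\Delta(\mu w)\,\dd t+\dd Y
\end{equation}
if, for all $t\in I$ and $\varphi\in H^2_\nu$,
\[
\langle w(t)-w(s),\varphi\rangle=\int_s^t\langle\mu w,\Delta\varphi\rangle\,\dd t'+\langle Y_t-Y_s,\varphi\rangle .
\]
Set $\cW(I):=H^1(I;L^2(D))\cap L^2(I;H^2_\nu)$. This space embeds into $C(I;H^1(D))$.

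\begin{lemma}\label{lem:ibp}
If $w$ solves \eqref{eq:lin}, $t\in I$ and $\phi\in\cW([s,t])$, then
\begin{equation}\label{eq:ibp}
\begin{split}
\langle w(t),\phi(t)\rangle={}&\langle w(s)+Y_t-Y_s,\phi(s)\rangle+\int_s^t\langle w,\partial_{t'}\phi+\mu\Delta\phi\rangle\,\dd t'\\
&+\int_s^t\langle Y_t-Y_{t'},\partial_{t'}\phi\rangle\,\dd t'.
\end{split}
\end{equation}
If $\dd Y$ is replaced by $\dd Y-b\,\dd t$ with $b$ bounded, the right-hand side acquires the term $-\int_s^t\langle b,\phi\rangle\,\dd t'$.
\end{lemma}
\begin{proof}
The function $t'\mapsto w(t')+Y_t-Y_{t'}$ is absolutely continuous in $(H^2_\nu)'$, with derivative $\Delta(\mu w)$. The product rule gives \eqref{eq:ibp} for $\phi\in C^1([s,t];H^2_\nu)$. Such functions are dense in $\cW([s,t])$, and each term is continuous on that space. The last assertion follows from Fubini's theorem.
\end{proof}

If $\phi$ solves the adjoint equation $\partial_{t'}\phi+\mu\Delta\phi=0$, then \eqref{eq:ibp} is the weak form of \eqref{eq:PV}. Since the lemma is deterministic, $\phi$ may depend on $\omega$ in any way. For a constant $a\in[\lambda,\Lambda]$ we define the pathwise convolution
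\[
Z_a(s,t):=P_{a(t-s)}(Y_t-Y_s)-a\int_s^t\Delta P_{a(t-t')}(Y_t-Y_{t'})\,\dd t'.
\]
By \eqref{eq:smooth} and $\alpha<\frac12$,
\begin{equation}\label{eq:Z}
\|Z_a(s,t)\|_\infty\le C(t-s)^{1/4}\hol Y_{[s,t]},\qquad \|Z_a(s,t)\|_{C^\alpha}\le C\hol Y_{[s,t]}.
\end{equation}
By dominated convergence, $(a,t)\mapsto Z_a(s,t)$ is continuous with values in $C(\Dbar)$. If $Y_t=\int_s^tb\,\dd t'$, then $Z_a(s,t)=\int_s^tP_{a(t-t')}b(t')\,\dd t'$.

\begin{lemma}\label{lem:frozen}
Let $w$ solve \eqref{eq:lin} with $\mu\in\cC^\alpha(I)$ and $w(s)\in C(\Dbar)$.
\begin{itemize}
\item[i)] The function $w$ is continuous on $I\times\Dbar$. For every $(t,x)$, with $a:=\mu(t,x)$,
\begin{equation}\label{eq:frozen}
\begin{split}
w(t,x)={}&\big[P_{a(t-s)}w(s)+Z_a(s,t)\big](x)\\
&+\int_s^t\!\!\int_D\Delta\Gamma_{a(t-t')}(x,y)\,(\mu(t',y)-a)\,w(t',y)\,\dd y\,\dd t'.
\end{split}
\end{equation}
\item[ii)] If $\mu$ is constant, then $\|w\|_{\cC^\alpha(I)}\le C(\|w(s)\|_{C^\alpha}+\hol Y_I)$. If moreover $T=s+1$, then $\|w\|_{\cC^\alpha([s+1/2,s+1])}\le C(\|w(s)\|_\infty+\hol Y_I)$.
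\end{itemize}
The constants depend only on $D,\alpha,\lambda,\Lambda$ and an upper bound for $|I|$.
\end{lemma}
\begin{proof}
i) Fix $(t,x)$ and use $\phi(t',y)=\Gamma_{a(t-t')+h}(x,y)$, $h\in(0,1)$, in \eqref{eq:ibp}. This gives \eqref{eq:frozen} with $P_h$ applied to $w(t)$ and to the square bracket, and with $\Gamma_{a(t-t')+h}$ in the integral. Let $\varrho$ be the parabolic distance between $(t,x)$ and $(t',y)$. By \eqref{eq:upper}, the factor multiplying $w(t',y)$ is bounded by $C\varrho^{\alpha-N-2}$, uniformly in $h$. This function is locally integrable, so its convolution with $|w|$ is finite almost everywhere. Letting $h\to0$ along a subsequence, we obtain \eqref{eq:frozen} for almost every $(t,x)$.

Write this identity as $w=w^0+Kw$, where $w^0$ is continuous. The function $\varrho^{\alpha-N-2}$ is locally integrable to a power larger than one. Hence finitely many applications of Young's inequality show that $w$ is bounded. The kernel of $K$ is continuous in $(t,x)$ for $t\neq t'$ and uniformly integrable, so $Kw$ is continuous. Thus $w$ is continuous and \eqref{eq:frozen} holds everywhere.

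ii) Now $K=0$, and the spatial estimates follow from \eqref{eq:smooth} and \eqref{eq:Z}. For the regularity in time, apply \eqref{eq:frozen} on $[t',t]$ to get
\[
w(t)-w(t')=(P_{a(t-t')}-\mathrm{Id})w(t')+Z_a(t',t),
\]
and use \eqref{eq:smooth} and \eqref{eq:Z} again.
\end{proof}

\section{Local solutions and an Ornstein--Uhlenbeck-type process}\label{sec:loc}

We impose the following conditions on \eqref{eq:main}.

\begin{assumptions}\label{ass}\hfill
\begin{enumerate}[label=\textup{(\textbf{A\arabic*})},leftmargin=*]
\item The constants $d_j$ are positive. The functions $\mu_i:\R_+^n\to(0,\infty)$ and $f_i,g_j:\R_+^{m+n}\to\R$ are locally Lipschitz. The maps $\sigma_i,\eta_j:D\times\R_+^{m+n}\to\ell^2$ are measurable, and locally Lipschitz in $(u,v)$ uniformly in $x$.
\item If $u_i=0$, then $f_i\ge0$ and $\sigma_i=0$. If $v_j=0$, then $g_j\ge0$ and $\eta_j=0$.
\item There is a constant $C$ such that $g_j^+(u,v)+\|\eta_j(x,u,v)\|_{\ell^2}\le C(1+|v|)$.
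\item For every $R>0$ there are $C_R>0$ and $\beta=\beta_R\ge1$ such that, for $|v|\le R$,
\[
f_i^+(u,v)+\|\sigma_i(x,u,v)\|_{\ell^2}\le C_R(1+|u|),\qquad g_j^-(u,v)\le C_R(1+|u|)^\beta .
\]
\item The initial datum is $\mathcal F_0$-measurable, with $u_0\in C(\Dbar;\R^m_+)$ and $v_0\in C^\alpha(\Dbar;\R^n_+)$ almost surely.
\end{enumerate}
\end{assumptions}

The examples \eqref{eq:SKT} and \eqref{eq:cons} satisfy these conditions. An admissible noise is $\sigma=(e_l(x)u)_l$, $\eta=(\tilde e_l(x)v)_l$ with $\sup_x\sum_l(e_l^2+\tilde e_l^2)<\infty$. No spatial regularity of the noise is needed, and $f_i^-$ may grow arbitrarily fast.

\subsection{Local existence of solutions}

\begin{definition}\label{def:sol}
Let $\tau>0$ be a stopping time. A local solution of \eqref{eq:main} is an adapted process $(u,v)$ with paths in $C([0,\tau);C(\Dbar;\R_+^{m+n}))$ and initial value $(u_0,v_0)$ which has the following property almost surely. On every compact interval $[0,T]\subset[0,\tau)$, the function $u_i$ solves \eqref{eq:lin} with $\mu=\mu_i(v)$ and $\dd Y=f_i\,\dd t+\sigma_i\,\dd W$, and $v_j$ solves \eqref{eq:lin} with $\mu=d_j$ and $\dd Y=g_j\,\dd t+\eta_j\,\dd W$. The solution is global if $\tau=\infty$ almost surely.
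\end{definition}

By Lemmas~\ref{lem:noise} and \ref{lem:frozen}, $v$ is H\"older continuous and each component of a solution satisfies the pathwise mild formula \eqref{eq:frozen}. In view of the uniqueness proved below, we can localize on sets in $\mathcal F_0$. We therefore assume from now on that $\|u_0\|_\infty+\|v_0\|_{C^\alpha}\le M_0-1$ for a deterministic integer $M_0$.

We use the following form of the theorem of Krylov and Rozovskii \cite[Theorems 4.2.4 and 4.2.5]{LR}. Let $\cV\subset\cH\subset\cV'$ be a Gelfand triple of separable Hilbert spaces. Let $A:\cV\to\cV'$ and $B:\cV\to\mathcal L_2(\ell^2,\cH)$ be progressively measurable, and uniformly in $(t,\omega)$ Lipschitz and bounded at $0$. Assume that, for some $c>0$,
\begin{equation}\label{eq:mono}
2\langle A(w)-A(w'),w-w'\rangle_{\cV',\cV}+\|B(w)-B(w')\|_{\mathcal L_2}^2\le-c\|w-w'\|_\cV^2+C\|w-w'\|_\cH^2 .
\end{equation}
Then $\dd w=A(w)\,\dd t+B(w)\,\dd W$, with initial value in $L^2(\Omega,\mathcal F_0;\cH)$, has a unique solution in $L^2(\Omega;C([0,T];\cH)\cap L^2(0,T;\cV))$. Moreover, It\^o's formula holds for $\|\cdot\|_\cH^2$.

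\begin{proposition}\label{prop:local}
Under Assumptions~\ref{ass}, any two local solutions of \eqref{eq:main} agree as long as both exist. There is a local solution on $[0,\tau)$ such that the stopping times
\[
\tau_M:=\inf\{t<\tau:\|(u,v)(t)\|_\infty\ge M\},\qquad M\ge M_0,\quad\inf\emptyset:=\infty,
\]
are positive and increase to $\tau$, and such that $\tau_M<\tau$ on $\{\tau<\infty\}$.
\end{proposition}
\begin{proof}
\emph{Step 1: a monotone truncation.} Fix $M\ge M_0$. A superscript $M$ indicates that each component of the argument $w=(u,v)$ is first projected onto $[0,M]$. Choose $0<\lambda\le\Lambda$ such that all $d_j$ and $\mu_i^M$ take values in $[\lambda,\Lambda]$. Set
\[
\Phi_i(w):=\lambda u_i+(\mu_i^M(v)-\lambda)\max\{-M,\min\{u_i,M\}\},\qquad \Phi_{m+j}(w):=d_jv_j .
\]
The map $\Phi$ is globally Lipschitz, and $\Phi_i(w)=\mu_i^M(v)u_i$ if $|u_i|\le M$. Consider
\begin{equation}\label{eq:trunc}
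\dd w=[\Delta\Phi(w)+(f^M,g^M)(w)]\,\dd t+(\sigma^M,\eta^M)(x,w)\,\dd W .
\end{equation}
Let $c_l=1$ for $l\le m$ and $c_l=K$ for $l>m$. Since $\Phi_i-\lambda u_i$ is nondecreasing in $u_i$ and Lipschitz in $v$, for large $K$ we have
\[
\sum_lc_l(\Phi_l(w)-\Phi_l(w'))(w_l-w_l')\ge\frac\lambda2\sum_l|w_l-w'_l|^2 .
\]
Take $\cV=L^2(D)^{m+n}$ and $\cH=(H^1(D)')^{m+n}$, the latter with inner product $\sum_lc_l\langle w_l,Jw_l'\rangle$, where $J=(\theta-\Delta)^{-1}$ is the Neumann resolvent. We have $\Delta J=\theta J-\mathrm{Id}$ and $0\le J\le\theta^{-1}$. Hence, for \eqref{eq:trunc}, the left-hand side of \eqref{eq:mono} is at most
\[
-\lambda\|w-w'\|_\cV^2+C_\theta\|w-w'\|_\cV\|w-w'\|_\cH+C\theta^{-1}\|w-w'\|_\cV^2,
\]
with $C$ independent of $\theta$. So \eqref{eq:mono} holds for large $\theta$, and \eqref{eq:trunc} has a unique global solution $w=(u,v)$. The same computation applies to scalar equations with leading part $\Delta(a\,\cdot\,)$, for any progressively measurable $a$ with values in $[\lambda,\Lambda]$.

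\emph{Step 2: nonnegativity.} Let $y$ be one component of $w$ and regard the others as given. Then
\[
\dd y=[\Delta(ay)+F(t,x,y)]\,\dd t+G(t,x,y)\,\dd W,
\]
where $\lambda\le a\le\Lambda$ and the random functions $F,G$ are bounded and Lipschitz in $y$. By (\textbf{A2}), $F\ge0$ and $G=0$ for $y\le0$. The coefficient $a^h(t):=P_ha(t)$ takes values in $[\lambda,\Lambda]$, and $|\nabla a^h|\le C_h$. Hence the equation with $a^h$ in place of $a$ has a solution $y^h$ in the triple $H^1\subset L^2\subset(H^1)'$. It\^o's formula for the negative part gives
\[
\frac{\dd}{\dd t}\E\|(y^h)^-\|_{L^2}^2\le C_h\,\E\|(y^h)^-\|_{L^2}^2,
\]
so $y^h\ge0$. The estimate of Step 1, applied to $y^h-y$, and Gronwall's lemma yield
\[
\E\|y^h-y\|^2_{L^2((0,T)\times D)}\le C\,\E\|(a^h-a)y\|^2_{L^2((0,T)\times D)},
\]
with $C$ independent of $h$. The right-hand side tends to zero by dominated convergence. Thus $y\ge0$.

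\emph{Step 3: continuity.} Lemmas~\ref{lem:noise} and \ref{lem:frozen} ii) show that $v\in\cC^\alpha([0,T])$ almost surely. Let $\tilde u_i$ solve the linear equation
\[
\dd\tilde u_i=[\Delta(\mu_i^M(v)\tilde u_i)+f_i^M(w)]\,\dd t+\sigma_i^M(x,w)\,\dd W,\qquad\tilde u_i(0)=u_{0,i}.
\]
It is continuous by Lemma~\ref{lem:frozen} i). Let $\tau_M>0$ be the first time at which $\|(\tilde u,v)\|_\infty$ reaches $M$. On $[0,\tau_M]$ we have
\[
\partial_t(u_i-\tilde u_i)=\Delta\big(\Phi_i(u,v)-\Phi_i(\tilde u,v)\big).
\]
Testing with $J(u_i-\tilde u_i)$ and using monotonicity in $u_i$ gives $u=\tilde u$ there. Therefore $w$ is continuous and solves \eqref{eq:main} up to time $\tau_M$.

Any local solution solves \eqref{eq:trunc} until its supremum norm reaches $M$, so \eqref{eq:mono} implies uniqueness. In particular, the solutions constructed for different $M$ are consistent. They define a solution up to $\tau:=\sup_M\tau_M$. By continuity, $\tau_M<\tau_{M+1}$ whenever $\tau_M<\infty$.
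\end{proof}

\subsection{Subtracting an Ornstein--Uhlenbeck-type process}

Let $(u,v)$ be the solution from Proposition~\ref{prop:local}. For $t<\tau$ we define
\begin{equation}\label{eq:split}
V_j(t):=\int_0^tP_{d_j(t-s)}\,g_j^-(u,v)(s)\,\dd s,\qquad \hat v_j:=v_j+V_j .
\end{equation}
The process $\hat v_j$ is of Ornstein--Uhlenbeck type. It solves
\begin{equation}\label{eq:OU}
\dd\hat v_j=d_j\Delta\hat v_j\,\dd t+\dd\hat Y^j,\qquad\dd\hat Y^j:=g_j^+\,\dd t+\eta_j\,\dd W,\qquad\hat v_j(0)=v_{0,j}.
\end{equation}
The remainder $V_j$ is continuous and satisfies
\begin{equation}\label{eq:super}
0\le V_j\le\hat v_j,\qquad V_j(t)\ge P_{d_j(t-s)}V_j(s)\quad\text{for }s\le t .
\end{equation}

\begin{lemma}\label{lem:OU}
For every $T>0$, the norms $\|\hat v_j\|_{\cC^\alpha([0,\tau\wedge T))}$ are finite almost surely. In particular, $v$ and $V$ are almost surely bounded on $[0,\tau\wedge T)\times\Dbar$.
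\end{lemma}
\begin{proof}
Let $k=\max\{p,17\}$ and $\psi_M(t):=\sum_j\E\|\hat v_j\|^k_{\cC^\alpha([0,t\wedge\tau_M])}$. We apply Lemma~\ref{lem:frozen} ii) to \eqref{eq:OU}, and Lemma~\ref{lem:noise} to $\hat Y^j$ stopped at $t\wedge\tau_M$. This shows first that $\psi_M$ is finite. By (\textbf{A3}) and $0\le v_j\le\hat v_j$, it also gives
\[
\psi_M(t)\le C+C\int_0^t\psi_M(s)\,\dd s,\qquad t\le T,
\]
with $C$ independent of $M$. Gronwall's lemma and monotone convergence conclude the proof.
\end{proof}

\section{Global solutions of cross-diffusion systems}\label{sec:glob}

The next two subsections are deterministic. We fix a point $z_0=(t_0,x_0)$ with $x_0\in\Dbar$ and a radius $r_0\in(0,\frac12]$. For $r\le r_0$ we write
\[
B_r:=\{x\in D:|x-x_0|<r\},\qquad Q_r:=(t_0-r^2,t_0)\times B_r .
\]
Note that $|B_r|$ is comparable to $r^N$, uniformly in $x_0$. We use the normalized quantities
\[
\|w\|_{k,r}:=\Big(r^{-N-2}\int_{Q_r}|w|^k\Big)^{1/k},\qquad\osc_r w:=\inf_{a\in\R}\|w-a\|_{2,r}.
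\]
No constant below depends on $z_0$ or $r_0$.

\subsection{Oscillation of the motility}

\begin{definition}
Let $\cN:(0,\infty)\to\N$. A function $\mu$ is $\cN$-flat at $(z_0,r_0)$ if, for every $\delta>0$, at most $\cN(\delta)$ of the radii $r=2^{-k}r_0$, $k\ge0$, satisfy $\osc_r\mu>\delta$.
\end{definition}

This is not a modulus of continuity, because the exceptional radii may be arbitrarily small.

\begin{lemma}\label{lem:flat}
Let $I=[t_0-2r_0^2,t_0]$ and $v_j=\hat v_j-V_j$ on $I\times\Dbar$. Assume that $\|\hat v_j\|_{\cC^\alpha(I)}\le L$ and that $V_j$ is continuous and satisfies \eqref{eq:super} on $I$. Let $\bar\mu:\R^n\to\R$ be Lipschitz with constant $L$. Then $\bar\mu(v)$ is $\cN$-flat at $(z_0,r_0)$, with $\cN$ depending only on $D,\alpha,L,n$ and the $d_j$.
\end{lemma}
\begin{proof}
We have
\[
\osc_r\bar\mu(v)\le L\sum_j(\osc_r\hat v_j+\osc_rV_j),\qquad \osc_r\hat v_j\le CLr^\alpha .
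\]
It therefore suffices to treat a single $V_j$. Put $d=d_j$ and $U:=L-V_j$. Then $0\le U\le L$ and $U(t)\le P_{d(t-s)}U(s)$ for $s\le t$. For $0<h\le2r_0^2$ define
\[
\Theta(h):=\int_D\Gamma_{dh}(x_0,y)\,U(t_0-h,y)^2\,\dd y\in[0,L^2].
\]
For $h<h'$, expanding the square gives
\begin{equation}\label{eq:square}
\begin{split}
&\int_D\!\int_D\Gamma_{dh}(x_0,y)\Gamma_{d(h'-h)}(y,y')\,|U(t_0-h',y')-U(t_0-h,y)|^2\,\dd y'\,\dd y\\
&\quad=\Theta(h')+\Theta(h)-2\int_D\Gamma_{dh}(x_0,y)\,U(t_0-h,y)\,\big[P_{d(h'-h)}U(t_0-h')\big](y)\,\dd y\\
&\quad\le\Theta(h')-\Theta(h).
\end{split}
\end{equation}
In particular, $\Theta$ is nondecreasing.

Let $r_k=2^{-k}r_0$ and fix an integer $l\ge1$. Take $h'=2r_k^2$ and $h\in[2r_{k+l}^2,r_k^2]$. By \eqref{eq:lower}, the product of the two kernels in \eqref{eq:square} is at least $c_lr_k^{-2N}$ for $y,y'\in B_{r_k}$. Let $a_k$ be the mean of $U(t_0-2r_k^2,\cdot)$ over $B_{r_k}$. Jensen's inequality yields
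\[
r_k^{-N}\int_{B_{r_k}}|U(t_0-h,y)-a_k|^2\,\dd y\le C_l\big(\Theta(2r_k^2)-\Theta(2r_{k+l}^2)\big).
\]
For $0<h<2r_{k+l}^2$ we simply use $|U-a_k|\le L$. Integrating over $h\in(0,r_k^2)$, we find
\[
(\osc_{r_k}V_j)^2\le C4^{-l}L^2+C_l\big(\Theta(2r_k^2)-\Theta(2r_{k+l}^2)\big).
\]
The differences on the right are nonnegative, and their sum over $k$ is at most $lL^2$. Given $\delta$, choose $l$ with $C4^{-l}L^2\le\delta^2/2$. Then at most $2C_llL^2\delta^{-2}$ indices $k$ satisfy $\osc_{r_k}V_j>\delta$.
\end{proof}

\subsection{A pathwise bootstrap}

In this subsection $I=[t_0-r_0^2,t_0]$, and $\mu:I\times\Dbar\to[\lambda,\Lambda]$ is continuous. We consider a continuous solution $w\ge0$ of
\begin{equation}\label{eq:sub}
\dd w=\Delta(\mu w)\,\dd t+\dd Y-b\,\dd t\quad\text{on }I,\qquad 0\le b\in L^\infty(I\times D).
\end{equation}
We abbreviate $\hol Y=\hol Y_I$ and $\widetilde Y_t=Y_{t_0}-Y_t$. H\"older's inequality and $p=4N$ give
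\begin{equation}\label{eq:Yloc}
\|\widetilde Y\|_{2,r}\le Cr^{-N/p}r^{3/4}\hol Y=Cr^{1/2}\hol Y .
\end{equation}
We work with the conjugate exponents
\[
q:=\frac{2(N+2)}N,\qquad q':=\frac{2(N+2)}{N+4}\in(1,2),\qquad\text{for which}\quad\frac1{q'}=\frac12+\frac1{N+2}.
\]
Unless indicated otherwise, constants depend only on $D,\alpha,\lambda,\Lambda$. In particular, they do not depend on $b$ or on the modulus of continuity of $\mu$.

\begin{lemma}\label{lem:test}
Let $r\le r_0$. There is a function $\zeta$ with values in $[0,1]$ and $\zeta=1$ on $Q_{r/2}$ such that every nonnegative $\phi\in\cW([t_0-r^2,t_0])$ with $\phi(t_0)=0$ satisfies
\begin{equation}\label{eq:test}
-\int_{Q_r}\zeta w\,(\partial_t\phi+\mu\Delta\phi)\le C\int_{Q_r\setminus Q_{r/2}}w\Big(\frac\phi{r^2}+\frac{|\nabla\phi|}r\Big)+C\int_{Q_r}|\widetilde Y|\Big(|\partial_t\phi|+\frac\phi{r^2}\Big).
\end{equation}
\end{lemma}
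\begin{proof}
By \eqref{eq:upper}, for a small constant $c_0$ the function $P_{c_0r^2}\mathbf 1_{B_{3r/4}}$ is at least $\frac34$ on $B_{r/2}$ and at most $\frac14$ outside $B_r$. Compose it with a smooth function into $[0,1]$ that vanishes on $[0,\frac14]$ and equals $1$ on $[\frac34,1]$. Multiply the result by a time cutoff that vanishes at $t_0-r^2$ and equals $1$ on $[t_0-r^2/4,t_0]$. This gives a smooth $\zeta$ that vanishes for $x\notin B_r$ and satisfies
\[
\partial_\nu\zeta=0,\qquad r|\nabla\zeta|+r^2|\Delta\zeta|+r^2|\partial_t\zeta|\le C .
\]
Now apply Lemma~\ref{lem:ibp} to $\zeta\phi$ on $[t_0-r^2,t_0]$. The terms at both endpoints vanish, so
\[
0\le\int_{Q_r}b\zeta\phi=\int_{Q_r}w\big(\partial_t(\zeta\phi)+\mu\Delta(\zeta\phi)\big)+\int_{Q_r}\widetilde Y\,\partial_t(\zeta\phi).
\]
Expanding the derivatives gives \eqref{eq:test}.
\end{proof}

\begin{lemma}\label{lem:RH}
For $r\le r_0$ we have $\|w\|_{2,r/2}\le C\big(\|w\|_{q',r}+r^{1/2}\hol Y\big)$.
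\end{lemma}
\begin{proof}
Let $F=w\mathbf 1_{Q_{r/2}}$. All norms of $\phi$ and $F$ in this proof are taken over $(t_0-r^2,t_0)\times D$. The adjoint problem
\[
\partial_t\phi+\mu\Delta\phi=-F,\qquad\partial_\nu\phi=0,\qquad\phi(t_0)=0
\]
has a solution $0\le\phi\in\cW$ with
\[
\|\nabla\phi\|_{L^\infty_tL^2_x}+\|\Delta\phi\|_{L^2}+\|\partial_t\phi\|_{L^2}\le C\|F\|_{L^2}.
\]
Indeed, for smooth $\mu$ and smooth, compactly supported $F\ge0$, this follows from the maximum principle and from multiplying the equation by $\Delta\phi$. The constant depends only on $\lambda$ and $\Lambda$, so the general case follows by approximation and weak compactness.

Integration in time gives $\|\phi\|_{L^\infty_tL^2_x}\le Cr\|F\|_{L^2}$ and $\|\phi\|_{L^2}\le Cr^2\|F\|_{L^2}$. The Gagliardo--Nirenberg inequality implies
\[
\|\psi\|_{L^q}\le C\big(\|\psi\|_{L^\infty_tL^2_x}+\|\psi\|_{L^2_tH^1_x}\big),
\]
with $C$ independent of the time interval. We apply it to $\phi$ and $\nabla\phi$ and use the $H^2$-regularity of the Neumann problem. This gives
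\[
r^{-1}\|\phi\|_{L^q}+\|\nabla\phi\|_{L^q}\le C\|F\|_{L^2}.
\]
Inserting $\phi$ into \eqref{eq:test}, we obtain
\[
\|F\|_{L^2}^2\le C\big(r^{-1}\|w\|_{L^{q'}(Q_r)}+\|\widetilde Y\|_{L^2(Q_r)}\big)\|F\|_{L^2}.
\]
The claim follows from \eqref{eq:Yloc} and the identity $\frac{N+2}{q'}-1=\frac{N+2}2$.
\end{proof}

\begin{lemma}\label{lem:step}
There is a constant $C_0\ge1$ such that, for all $r\le r_0$ and $\kappa\in(0,\frac18]$,
\begin{equation}\label{eq:step}
\|w\|_{q',\kappa r}\le C_0\Big(1+\kappa^{-\frac{N+4}2}(\osc_r\mu)^{\frac2{N+2}}\Big)\|w\|_{q',r}+C_0\kappa^{-\frac{N+4}2}r^{1/2}\hol Y .
\end{equation}
\end{lemma}
\begin{proof}
Let $a\in[\lambda,\Lambda]$ be the mean of $\mu$ over $Q_r$. Since $|\mu-a|\le\Lambda$,
\[
\|\mu-a\|_{N+2,r}\le C(\osc_r\mu)^{2/(N+2)}.
\]
Let $F\ge0$ vanish outside $Q_{\kappa r}$ and satisfy $\|F\|_{L^q}=1$. Set $\phi(t)=\int_t^{t_0}P_{a(t'-t)}F(t')\,\dd t'\ge0$, so that
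\[
-(\partial_t\phi+\mu\Delta\phi)=F-(\mu-a)\Delta\phi .
\]
By \eqref{eq:MR}, the functions $\Delta\phi$, $\partial_t\phi$ and $r^{-2}\phi$ are bounded by $C$ in $L^q(Q_r)$. The set $Q_{r/2}\setminus Q_{r/4}$ has parabolic distance at least $r/8$ from $Q_{\kappa r}$. On this set \eqref{eq:upper} therefore gives
\[
\phi+r|\nabla\phi|\le Cr^{-N}\|F\|_{L^1}\le Cr^{-N}(\kappa r)^{\frac{N+4}2}.
\]
We now use \eqref{eq:test} with $r/2$ in place of $r$, together with H\"older's inequality:
\[
\int_{Q_{\kappa r}}wF\le C\|\mu-a\|_{L^{N+2}(Q_r)}\|w\|_{L^2(Q_{r/2})}+C(\kappa r)^{\frac{N+4}2}\|w\|_{1,r}+C\|\widetilde Y\|_{L^{q'}(Q_r)}.
\]
Take the supremum over $F$ and divide by $(\kappa r)^{(N+4)/2}$. By \eqref{eq:Yloc},
\[
\|w\|_{q',\kappa r}\le C\|w\|_{q',r}+C\kappa^{-\frac{N+4}2}\Big((\osc_r\mu)^{\frac2{N+2}}\|w\|_{2,r/2}+r^{1/2}\hol Y\Big).
\]
Lemma~\ref{lem:RH} and the bound $\osc_r\mu\le C$ yield \eqref{eq:step}.
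\end{proof}

The constant $C_0$ does not depend on $\kappa$. This is the reason why the exponent $\varepsilon$ in the next estimate is arbitrary.

\begin{proposition}\label{prop:point}
Assume in addition that $\mu$ is $\cN$-flat at $(z_0,r_0)$, that $\|\mu\|_{\cC^\alpha(I)}\le H$ with $H\ge1$, and that $w\le M$ on $I\times\Dbar$. Then, for every $\varepsilon>0$,
\begin{equation}\label{eq:point}
w(z_0)\le\frac M2+C_\varepsilon H^\varepsilon\big(\|w\|_{q',r_0}+r_0^{1/2}\hol Y\big),
\end{equation}
where $C_\varepsilon$ depends only on $\varepsilon,\cN,D,\alpha,\lambda,\Lambda$.
\end{proposition}
\begin{proof}
\emph{Step 1: iteration over the scales.} Choose $\kappa=2^{-l}\le\frac18$ with $2C_0\le\kappa^{-\alpha\varepsilon}$. Then choose $\delta>0$ with $\kappa^{-(N+4)/2}\delta^{2/(N+2)}=1$. Set
\[
E_k:=\|w\|_{q',\kappa^kr_0}+C_0\kappa^{-\frac{N+4}2}r_0^{1/2}\hol Y .
\]
If $\osc_{\kappa^kr_0}\mu\le\delta$, then \eqref{eq:step} gives $E_{k+1}\le2C_0E_k$. This fails for at most $\cN(\delta)$ indices $k$, and for those \eqref{eq:step} still gives $E_{k+1}\le C_\kappa E_k$ with $C_\kappa\ge1$. Hence
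\begin{equation}\label{eq:iter}
E_k\le C_\kappa^{\cN(\delta)}\kappa^{-\alpha\varepsilon k}E_0\qquad\text{for all }k\ge0 .
\end{equation}

\emph{Step 2: the smallest scale.} Let $0<h\le r^2\le r_0^2$ and $a=\mu(z_0)$. We apply \eqref{eq:frozen} on $[t_0-h,t_0]$. The contribution of $b$ is nonpositive. By \eqref{eq:upper}, the double integral is at most $CHM\int_0^hs^{\alpha/2-1}\,\dd s$. Together with \eqref{eq:Z}, this gives
\[
w(z_0)\le\big[P_{ah}w(t_0-h)\big](x_0)+C_1Hr^\alpha M+Cr^{1/2}\hol Y,
\]
where we may take $C_1\ge1$. By \eqref{eq:upper} there is a constant $c_1\in(0,1)$ such that $\int_{D\setminus B_r}\Gamma_{ah}(x_0,y)\,\dd y\le\frac14$ for $h\le c_1r^2$. Averaging over $h\in[c_1r^2/2,c_1r^2]$, we obtain
\begin{equation}\label{eq:small}
w(z_0)\le C\|w\|_{1,r}+\Big(\frac14+C_1Hr^\alpha\Big)M+Cr^{1/2}\hol Y .
\end{equation}
Let $k\ge0$ be the smallest integer for which $r=\kappa^kr_0$ satisfies $C_1Hr^\alpha\le\frac14$. Then $\kappa^{-\alpha k}\le4C_1\kappa^{-\alpha}H$. Moreover, \eqref{eq:small} gives $w(z_0)\le M/2+CE_k$. Now \eqref{eq:iter} implies \eqref{eq:point}.
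\end{proof}

\subsection{Global existence}

We can now prove the main result.

\begin{theorem}\label{thm:global}
Let $N\ge1$ and let Assumptions~\ref{ass} hold. Then \eqref{eq:main} has a unique global solution. Almost surely, its paths belong to $C([0,\infty);C(\Dbar;\R^{m+n}_+))$ and its components satisfy the pathwise mild formula \eqref{eq:frozen}.
\end{theorem}
\begin{proof}
We have to show that $\tau=\infty$ almost surely in Proposition~\ref{prop:local}. By Lemma~\ref{lem:OU}, it suffices to prove that
\[
\Omega_{R,T}:=\Big\{\tau\le T,\ \sup_{t<\tau}\|v(t)\|_\infty\le R\Big\}
\]
is a null set for all integers $R\ge M_0$ and $T\ge1$. Let $\beta=\beta_R$ be as in (\textbf{A4}) and put
\[
\varepsilon:=\frac1{8N(\beta+1)},\qquad\varsigma_M:=\tau_M\wedge T\wedge\inf\{t<\tau:\|v(t)\|_\infty>R\}.
\]
On $\Omega_{R,T}$ we have $\varsigma_M=\tau_M$.

\emph{Step 1: the mass.} Let $X(t):=1+\sum_i\int_Du_i(t)\,\dd x$. Testing the equations with $\varphi=1$ and using (\textbf{A4}), we see that $e^{-Ct}X(t)$, stopped at $\varsigma_M$, is a nonnegative supermartingale. Here $C$ does not depend on $M$. The maximal inequality and the limit $M\to\infty$ give
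\begin{equation}\label{eq:mass}
\sup_{t<\tau}X(t)<\infty\qquad\text{almost surely on }\Omega_{R,T}.
\end{equation}

\emph{Step 2: the noise.} Let $Y^i_t:=\int_0^tf_i^+\,\dd s+\int_0^t\sigma_i\,\dd W$. Up to time $\varsigma_M$ both integrands are bounded by $CM$. By Lemma~\ref{lem:noise} and Markov's inequality, for every large $k$,
\[
\PP\big(\hol{Y^i}_{[0,\varsigma_M]}>M^{1+\varepsilon}\big)\le C_kM^{-k\varepsilon}.
\]
We take $k>1/\varepsilon$ and apply the Borel--Cantelli lemma. Almost surely on $\Omega_{R,T}$,
\begin{equation}\label{eq:BC}
\max_i\hol{Y^i}_{[0,\tau_M]}\le M^{1+\varepsilon}\qquad\text{for all sufficiently large integers }M .
\end{equation}

\emph{Step 3: the pathwise argument.} Suppose that $\PP(\Omega_{R,T})>0$. Fix $\omega\in\Omega_{R,T}$ for which the equations, \eqref{eq:mass}, \eqref{eq:BC} and the conclusion of Lemma~\ref{lem:OU} hold. From here on constants may depend on $\omega$, but not on $M$.

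For $M>R$ there are an index $i$ and a point $z_0=(\tau_M,x_0)$ such that $u_i(z_0)=M$, while $u_i\le M$ on $[0,\tau_M]\times\Dbar$. Put $r_0:=M^{-1/(2N)}$. Since $\tau_M\ge\tau_{M_0}>0$, we have $r_0\le\frac12$ and $2r_0^2\le\tau_M$ for large $M$. The function $w=u_i$ solves \eqref{eq:sub} with $\mu=\mu_i(v)$, $Y=Y^i$ and $b=f_i^-$. We check the hypotheses of Proposition~\ref{prop:point}.
\begin{itemize}
\item Since $|v|\le R$, the coefficient $\mu$ takes values in an interval $[\lambda,\Lambda]$ that does not depend on $M$.
\item We have $\mu=\bar\mu(v)$ for the globally Lipschitz function $\bar\mu=\mu_i^R$. By \eqref{eq:super} and Lemmas~\ref{lem:OU} and \ref{lem:flat}, $\mu$ is $\cN$-flat at $(z_0,r_0)$, with $\cN$ independent of $M$.
\item On $[0,\tau_M]$ we have $g_j^-\le CM^\beta$. Lemma~\ref{lem:frozen} ii) gives $\|V_j\|_{\cC^\alpha([0,\tau_M])}\le CM^\beta$. Hence we can take $H=CM^\beta$.
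\end{itemize}
Finally, \eqref{eq:mass} gives $\|u_i\|_{q',r_0}^{q'}\le Cr_0^{-N}M^{q'-1}=CM^{q'-1/2}$. As $q'<2$, it follows that $\|u_i\|_{q',r_0}\le CM^{3/4}$. Inserting these bounds and \eqref{eq:BC} into \eqref{eq:point}, we arrive at
\begin{equation}\label{eq:contra}
M\le\frac M2+CM^{\beta\varepsilon}\Big(M^{3/4}+M^{-\frac1{4N}}M^{1+\varepsilon}\Big)\le\frac M2+CM^{1-\frac1{8N}} .
\end{equation}
This is false for large $M$. Hence $\PP(\Omega_{R,T})=0$.
\end{proof}

\begin{remark}
In Step 3, the initial time $\tau_M-r_0^2$ is not a stopping time. The test functions in Lemmas~\ref{lem:RH} and \ref{lem:step}, and the frozen coefficient $\mu(z_0)$, also depend on the solution up to time $\tau_M$. None of them could serve as an It\^o integrand. By Lemma~\ref{lem:ibp}, the only information on the noise that they require is the single bound \eqref{eq:BC}.
\end{remark}

\subsection{Uniform bounds in the absence of noise}

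Proposition~\ref{prop:point} is local in time, so it also controls the long-time behavior.

\begin{theorem}\label{thm:uniform}
Let Assumptions~\ref{ass} hold with $\sigma=\eta=0$ and deterministic initial data. If the global solution satisfies $\sup_{t\ge0}(\|u(t)\|_{L^1}+\|v(t)\|_\infty)<\infty$, then $\sup_{t\ge0}\|u(t)\|_\infty<\infty$.
\end{theorem}
\begin{proof}
Otherwise $\tau_M<\infty$ for all $M$, and $\tau_M\to\infty$ by Theorem~\ref{thm:global}. For large $M$, define $V_j$ and $\hat v_j$ as in \eqref{eq:split}, with $\tau_M-1$ as initial time. Then \eqref{eq:super} holds on $[\tau_M-1,\tau_M]$. Since $v$ and $g_j^+$ are uniformly bounded, Lemma~\ref{lem:frozen} ii) gives
\[
\|\hat v_j\|_{\cC^\alpha([\tau_M-1/2,\tau_M])}\le C,\qquad\|V_j\|_{\cC^\alpha([\tau_M-1/2,\tau_M])}\le CM^\beta .
\]
Moreover, $\hol{Y^i}_{[\tau_M-1,\tau_M]}\le CM$ by (\textbf{A4}). All these constants are independent of $M$. Step 3 of the previous proof thus applies and leads to the contradiction \eqref{eq:contra}.
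\end{proof}

\begin{corollary}
Let $N\ge1$ and $\sigma=\eta=0$, and let $u_0,v_0\in W^{1,k}(D)$ be nonnegative, where $k>\max\{N,2\}$. Then the SKT system \eqref{eq:SKT} with $c_{11},c_{22}>0$ and the consumption system \eqref{eq:cons} each have a unique global classical solution. This solution is bounded on $[0,\infty)\times\Dbar$.
\end{corollary}
\begin{proof}
Both systems have smooth coefficients and an upper triangular diffusion matrix with positive diagonal. By \cite[Theorems 14.4, 14.6 and 15.5]{Am}, such a system has a unique maximal classical solution, which is global if it stays bounded on bounded time intervals. It is nonnegative by the maximum principle. Since $v_0$ is H\"older continuous, it coincides with the solution of Theorem~\ref{thm:global} and is therefore global.

For \eqref{eq:SKT}, comparison gives $v\le\max\{\|v_0\|_\infty,r_2/c_{22}\}$. The mass $X=\int_Du\,\dd x$ satisfies $X'\le r_1X-c_{11}|D|^{-1}X^2$, so it is bounded. For \eqref{eq:cons}, we have $v\le\|v_0\|_\infty$ and the mass is constant. In both cases Theorem~\ref{thm:uniform} applies.
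\end{proof}

\end{document}
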